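\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\be}{\mathbf e}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\title[Blow-up for the semigeostrophic equations]{Blow-up of small solutions to the \\ semigeostrophic equations in a channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{35Q86, 35J96, 35B44, 76U60}
\keywords{Semigeostrophic equations, Monge-Amp\`ere equation, partial Legendre transform, small data, finite time blow-up}

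\begin{abstract}
In this paper, we show that small data global regularity fails for the two dimensional semigeostrophic equations in a periodic channel. Every $C^\infty$ neighborhood of the state of rest contains real analytic data for which the Hessian of the pressure becomes unbounded in finite time. There is no external force. When the potential vorticity is constant, the partial Legendre transform reduces the equations to two coupled nonlocal Burgers equations, and it turns convexity into a linear one-sided bound. We prove by integral estimates that this bound cannot persist when a resonant long wave compresses a short wave on one of the walls.
\end{abstract}

\maketitle

\section{Introduction}

We consider the semigeostrophic equations
\begin{equation}\label{SG}
\begin{cases}
\ \partial_t\nabla P+(u\cdot\nabla)\nabla P=J(\nabla P-x)&\text{in }\Omega,\\
\ \dv u=0&\text{in }\Omega,\\
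\ u_2=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
in the channel $\Omega=\T\times(0,h)$, where $\T=\mathbb R/2\pi\mathbb Z$, $J(x_1,x_2)=(-x_2,x_1)$ and
$$P=p+\tfrac12|x|^2.$$
The pressure $p$ and the velocity $u$ are periodic in $x_1$. By a {\it smooth solution} on $[0,T)$ we mean a solution $(p,u)\in C^\infty(\overline\Omega\times[0,T))$ with $D^2P>0$. Pressures that differ by a function of $t$ are identified.

System \eqref{SG} is a basic model for large scale motion of the atmosphere and the ocean, and convexity of $P$ is its physical stability condition \cite{Ho, Cu}. The {\it potential vorticity} $\det D^2P$ is constant along trajectories, so \eqref{SG} couples a Monge-Amp\`ere equation to a transport equation. Global weak solutions have been constructed in various settings in \cite{BB, CF, ACDF1, ACDF2}, and their regularity in time is studied in \cite{Le, CGLWZ}. Smooth solutions exist for a short time on the torus \cite{Lo, CCF} and in smooth simply connected domains \cite{Si}. The classical front-forming solutions of Hoskins and Bretherton \cite{HB} are driven by an imposed deformation field or temperature gradient of infinite energy.

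The most favorable case for global regularity is that of small data. The energy $\int_\Omega|\nabla p|^2\,dx$ is conserved, so the state of rest $p=0$ is stable in the energy norm. Moreover, for small $p$ one has $\det D^2P\approx1+\Delta p$ and $u\approx J\nabla p$. Thus \eqref{SG} approaches the two dimensional Euler equations, whose smooth solutions are global. Loeper \cite{Lo} justified this limit on the torus, over bounded intervals of the Euler time. This leaves the question whether sufficiently small smooth data have global smooth solutions. We answer it negatively in every periodic channel.

\begin{theo}\label{main}
Let $h>0$, $\epsilon_0>0$ and let $k\geq2$ be an integer. There exists a real analytic function $p_0$ on $\overline\Omega$, with constant potential vorticity and
$$\|p_0\|_{C^k(\overline\Omega)}<\epsilon_0,$$
such that \eqref{SG} has a unique maximal smooth solution with initial value $p_0$, its existence time $T^*$ is finite, and
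\begin{equation}\label{blow}
\limsup_{t\to T^*}\|D^2p(\cdot,t)\|_{L^\infty(\Omega)}=\infty.
\end{equation}
On $[0,T^*)$, $\nabla p$ is bounded in $\Omega$ and all its space derivatives are bounded in each $\Omega'\Subset\Omega$.
\end{theo}

The data are perturbations of weak Couette flows. These are the steady solutions
$$p^\kappa=\tfrac12(\kappa^2-1)x_2^2,\qquad u^\kappa=\big((1-\kappa^2)x_2,0\big).$$
For each integer $m\geq4/h$, the equation
\begin{equation}\label{res}
(1-\kappa^2)\,m\kappa h=\tanh(m\kappa h)
\end{equation}
has exactly one root $\kappa_m$ in $(\frac34,1)$, and $\kappa_m\to1$ as $m\to\infty$. Theorem \ref{main} is a consequence of the following quantitative statement.

\begin{theo}\label{couette}
Let $m\geq4/h$ and $k\geq2$ be integers. There exist $C,a_0>0$ depending on $m$, $h$ and $k$ with the following property. For every $a\in(0,a_0)$ there is a real analytic $p_0$ with constant potential vorticity such that
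$$\|p_0-p^{\kappa_m}\|_{C^k(\overline\Omega)}\leq Ca,\qquad T^*\leq \frac Ca\log\frac1a.$$
The solution satisfies \eqref{blow} and the bounds stated after it.
\end{theo}

Our starting point is the method of Wang and Zhou \cite{WZ} for fourth order equations of Monge-Amp\`ere type in the plane (see also \cite{LZ}). They remove the Monge-Amp\`ere operator by the partial Legendre transform and then prove weighted integral estimates for the new equation. For \eqref{SG} the transform is the passage to the geostrophic coordinate, which is known to linearize the condition of constant potential vorticity \cite{HB}. It leads to a closed system for two functions on the walls (Proposition \ref{reduction}). The linear modes of this system are Kelvin waves, studied for stratified Couette flow in \cite{KMS}.

Condition \eqref{res} says that a Kelvin wave of the upper wall is at rest relative to the lower wall. Such a wave, of amplitude $a$, creates a point of compression on the lower wall, where we add a very small short wave $v$. The compression forces $\int|v|^3$ to grow almost like $e^{2at}$. On the other hand, convexity bounds $\int|v|^3$ by the energy of the wave (Lemma \ref{cubic}). The main estimate (Theorem \ref{energy}) shows that convexity also limits the growth of this energy to $e^{(2-\gamma)at}$, for an absolute constant $\gamma>0$. The two rates are incompatible. This comparison needs no two-sided bound on the slope of $v$, so it remains valid in the fully nonlinear regime.

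Growth of derivatives at a hyperbolic boundary point is familiar from the work of Kiselev and \v Sver\'ak \cite{KS} on the Euler equations. The idea of letting long waves generate a transport field that compresses short waves appears in \cite{MM, LMMT}, where it yields large but finite growth of Sobolev norms. The principal part of our system is the Burgers-Hilbert equation \cite{BH}. For that equation, see \cite{CCG, Y} for breaking from large or steep data, and \cite{HITW} for lower bounds on the lifespan by modified energies.

\begin{rem}
(1) Adding $\frac12x_3^2$ to $P$ gives solutions of the three dimensional semigeostrophic equations in $\Omega\times(0,1)$ that start arbitrarily close to a uniformly stratified state of rest and blow up.

(2) The proof uses both walls. It does not decide the regularity problem on the torus, and it does not describe the profile of the singularity.
\end{rem}

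In Section \ref{walls} we derive the system on the walls and construct the long wave. Section \ref{integral} contains the integral estimates. Theorems \ref{main} and \ref{couette} are proved in Section \ref{proofs}.

\section{The equations on the walls}\label{walls}

\subsection{The new system under the partial Legendre transform}

Let $p$ be periodic in $x_1$ with $D^2P>0$. Then $(\xi,\eta)=(P_{x_1},x_2)$ defines a diffeomorphism of $\mathbb R\times[0,h]$. The partial Legendre transform $P^\star(\xi,\eta)=x_1\xi-P$ satisfies
\begin{equation}\label{rel}
\begin{gathered}
P^\star_\xi=x_1,\qquad P^\star_\eta=-P_{x_2},\\
P^\star_{\xi\xi}=\frac1{P_{x_1x_1}},\qquad P^\star_{\xi\eta}=-\frac{P_{x_1x_2}}{P_{x_1x_1}},\qquad P^\star_{\eta\eta}=-\frac{\det D^2P}{P_{x_1x_1}},
\end{gathered}
\end{equation}
and $P^\star-\frac12\xi^2$ is periodic in $\xi$. Conversely, any $P^\star$ with this periodicity and $P^\star_{\xi\xi}>0$ determines $P$ by the same transform.

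Fix an integer $m\geq1$ and $\kappa\in(0,1)$, and set
$$L=m\kappa h,\qquad\beta=(1-\kappa^2)L.$$
Let $U=(f,g)$ be a pair of smooth real functions on $\T$ with mean zero. Define
$$\phi[U](y,z)=\sum_{n\neq0}\frac{\hat g_n\cosh nz-\hat f_n\cosh n(L-z)}{n\sinh nL}\,e^{iny}.$$
This function is harmonic in $\T\times(0,L)$, with $\phi_z=f$ on $z=0$ and $\phi_z=g$ on $z=L$. For $U=U(y,\tau)$ and $\phi=\phi[U]$, we put
\begin{equation}\label{ansatz}
P^\star(\xi,\eta,t)=\frac{\xi^2}2-\frac{\kappa^2\eta^2}2+\frac1{(m\kappa)^2}\,\phi\Big(m\xi,m\kappa\eta,\frac t\kappa\Big).
\end{equation}
By \eqref{rel}, this defines a function $P$ with $D^2P>0$ and $\det D^2P=\kappa^2$ exactly when
\begin{equation}\label{convex}
\phi_{yy}>-\kappa^2\quad\text{in }\T\times[0,L].
\end{equation}
Products of pairs are taken componentwise. With $c_n=\coth nL$ and $s_n=1/\sinh nL$, the new system is
\begin{equation}\label{new}
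U_\tau+\tfrac12(U^2)_y=\cL U,\qquad \widehat{\cL U}_n=iM_n\hat U_n,\qquad
M_n=\begin{pmatrix}-c_n&s_n\\-s_n&c_n-\beta n\end{pmatrix}.
\end{equation}

\begin{prop}\label{reduction}
Suppose $\phi[U_0]$ satisfies \eqref{convex}, and let $P_0$ be given by \eqref{ansatz}. Then \eqref{ansatz} is a one-to-one correspondence between smooth solutions of \eqref{SG} starting from $P_0$ and smooth solutions of \eqref{new} that start from $U_0$ and satisfy \eqref{convex}. There is a unique maximal smooth solution of \eqref{SG}. If its existence time $T^*$ is finite, then \eqref{blow} and the bounds stated after it hold.
\end{prop}

\begin{proof}
System \eqref{new} is a diagonal quasilinear hyperbolic system, with speeds $f$ and $\beta+g$, plus a Fourier multiplier bounded on every Sobolev space. By the classical energy method \cite[Chapter 2]{Ma}, smooth solutions exist locally, are unique, and continue as long as $\|U_y\|_{L^\infty}$ stays bounded.

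Write $D_t=\partial_t+u\cdot\nabla$. Assume for the moment only the first equation of \eqref{SG} and $D^2P>0$. Differentiating that equation and contracting with $(D^2P)^{-1}$, we get
\begin{equation}\label{pv}
D_t\log\det D^2P+\dv u=0,
\end{equation}
since $J$ is antisymmetric. We also have $D_tP_{x_1}=\eta+P^\star_\eta$ and $D_tP_{x_2}=\xi-P^\star_\xi$. Applying $D_t$ to $P^\star_\eta(P_{x_1},x_2,t)=-P_{x_2}$ therefore gives
$$P^\star_{\eta t}+(\eta+P^\star_\eta)P^\star_{\xi\eta}+P^\star_{\eta\eta}u_2=P^\star_\xi-\xi.$$
Here $P^\star_{\eta\eta}\neq0$. So, in terms of \eqref{ansatz}, the condition $u_2=0$ on $\partial\Omega$ is equivalent to
\begin{equation}\label{wall}
\phi_{z\tau}+\big((1-\kappa^2)z+\phi_z\big)\phi_{zy}=\phi_y\quad\text{on }z=0,\ L.
\end{equation}
For $\phi=\phi[U]$ this is \eqref{new}.

Given a solution $U$ satisfying \eqref{convex}, define $P$ by \eqref{ansatz} and set
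$$u=(D^2P)^{-1}\big(J(\nabla P-x)-\partial_t\nabla P\big).$$
Then \eqref{pv} and \eqref{wall} show that $(p,u)$ solves \eqref{SG}.

Conversely, take a smooth solution of \eqref{SG} starting from $P_0$. By \eqref{pv}, $\det D^2P\equiv\kappa^2$. So the function $\phi$ defined by \eqref{ansatz} is harmonic, has period $2\pi m$, and satisfies \eqref{convex} and \eqref{wall}. By \eqref{wall} the traces of $\phi_z$ keep mean zero. They solve \eqref{new} with frequencies in $m^{-1}\mathbb Z\setminus\{0\}$, and by uniqueness they have period $2\pi$. This proves the correspondence.

Let $T^*<\infty$. If $D^2P$ were bounded on $[0,T^*)$, then $P_{x_1x_1}\geq\kappa^2/P_{x_2x_2}$ would be bounded away from zero. By \eqref{rel}, $U_y$ would be bounded and \eqref{convex} would hold uniformly. The solution would then continue past $T^*$. Hence \eqref{blow} holds.

Finally, $p_{x_1x_1}>-1$ and periodicity give $|p_{x_1}|\leq2\pi$. Since $D_tP_{x_2}=p_{x_1}$, both $\nabla p$ and $\nabla\phi$ are bounded on $[0,T^*)$. Thus all space derivatives of the harmonic function $\nabla\phi$ are bounded away from the walls. The positive harmonic function $\kappa^2+\phi_{yy}$ has mean $\kappa^2$ on each horizontal circle, so the Harnack inequality gives it a positive lower bound there. The interior bounds follow from \eqref{rel}.
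\end{proof}

From now on we denote the variables in \eqref{new} by $(x,t)\in\T\times\mathbb R$. Integrals without limits are over $\T$, and $\|\cdot\|_s$ is the norm of $L^s(\T)$. Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}n$, and let $|D|=H\partial_x$. Then
$$\cL U=(Hf,\,-Hg-\beta g_x)+\cS U,$$
where $\cS$ is a Fourier multiplier with symbol $O(e^{-|n|L})$. On the walls, \eqref{convex} implies
\begin{equation}\label{adm}
|D|f+\partial_x(\cS U)_1\geq-1,\qquad -|D|g+\partial_x(\cS U)_2\geq-1.
\end{equation}
We call a smooth mean zero solution of \eqref{new} {\it admissible} if it satisfies \eqref{adm}.

\subsection{The resonant long wave}

Put $\beta_0=\tanh L$, and let $M_n^0$ be the matrix $M_n$ with $\beta=\beta_0$. Set
$$\be_0=(1,\cosh L),\qquad\be_1=(\cosh L,1),\qquad\Gamma=\operatorname{diag}(1,\cosh L).$$
The identities
\begin{equation}\label{null}
\Gamma(1,1)=\be_0,\qquad\Gamma\be_1=\cosh L\,(1,1)
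\end{equation}
will eliminate the worst resonant interactions.

\begin{lem}\label{spec}
Let $L\geq3$.
\begin{itemize}
\item[(i)] $M_1^0\be_0=0$ and $M_1^0\be_1=-\beta_0\be_1$.
\item[(ii)] If $\beta=\beta_0-\delta$, then
$$(M_2+\beta)(1,1)=\delta(-1,1),\qquad(M_2+\beta)(-1,1)=(2s_2+\delta)(1,1).$$
In particular, $-\beta_0$ is the only eigenvalue of $M_2^0$.
\item[(iii)] For $n\geq2$, $M_n^0$ is invertible and has no eigenvalue in common with $M^0_{n+1}$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (i) and (ii) follow by substitution, using $c_2-s_2=\beta_0$. The characteristic polynomial of $M_n^0$ is
$$\pi_n(\omega)=\omega^2+\beta_0n(\omega+c_n)-1,$$
and $\pi_n(0)>0$ for $n\geq2$. The numbers $d_n=n(c_n-1)=2n/(e^{2nL}-1)$ are positive and strictly decreasing. The only zero of $\pi_{n+1}-\pi_n$ is $-1+d$, where $d=d_n-d_{n+1}\in(0,d_n)$. For $n\geq2$,
$$\pi_n(-1+d)=d^2-2d+\beta_0(nd+d_n)>d\big(\beta_0(n+1)-2\big)>0.$$
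This proves (iii).
\end{proof}

We use the following conventions through the proof of Theorem \ref{break}. We fix $L_0\geq3$, a small $\varepsilon>0$ and an integer $N\geq4$, and assume
\begin{equation}\label{param}
3\leq L\leq L_0,\qquad\beta=\beta_0-\delta,\qquad\delta=a^{4/3}.
\end{equation}
The shift by $\delta$ splits the Jordan block $M_2^0$ into two real eigenvalues. Constants denoted by $C_1$ depend only on $L_0$. Constants denoted by $C$, and those implicit in $O(\cdot)$, may also depend on $\varepsilon$, $N$ and $k$. Both may change from line to line, and neither depends on $a$. We always take $a$ sufficiently small in terms of $L_0,\varepsilon,N,k$. For trigonometric polynomials of bounded degree, $O(\cdot)$ refers to the coefficients.

\begin{lem}\label{stokes}
There exist $\nu=O(\delta)$ and a pair $\bar U=(\bar f,\bar g)$ of mean zero cosine polynomials of degree at most $N$ such that
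$$\bar U=a\be_0\cos x+O(a^2),\qquad R:=\cL\bar U+\nu\bar U_x-\tfrac12(\bar U^2)_x=O(a^{N+1}).$$
\end{lem}

\begin{proof}
We use a Stokes expansion, regarding $\delta$ as an independent small parameter. Write $\cL=\partial_x\mathcal M$, where $\mathcal M$ has the even symbol $M_n/n$. We solve
$$(\mathcal M+\nu)\bar U=\tfrac12\bar U^2$$
modulo constants and $O(a^{N+1})$, with $\bar U=\sum_{j=1}^Na^jU_j$ and $\nu=\sum_{j=0}^{N-1}a^j\nu_j$.

By Lemma \ref{spec}(i), $M_1$ has a simple real eigenvalue $-\nu_0=O(\delta)$ with a real eigenvector $\be=\be_0+O(\delta)$. Take $U_1=\be\cos x$. For $j\geq2$ we need
$$(\mathcal M+\nu_0)U_j+\nu_{j-1}U_1=F_j,$$
where $F_j$ is a mean zero cosine polynomial of degree at most $j$, determined by the previous steps. For $2\leq n\leq N$ the matrix $M_n/n+\nu_0$ is invertible by Lemma \ref{spec}(iii). For $n=1$, the vector $\be$ and the range of $M_1+\nu_0$ span $\mathbb R^2$. So each step is solvable, with bounds uniform in $\delta$ and $L$. Since $F_2$ contains only $\cos2x$, we have $\nu_1=0$. The lemma follows because $a^2\leq\delta\leq a$.
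\end{proof}

For a solution $U$ of \eqref{new}, write
$$U(x+\nu t,t)=\bar U(x)+V(x,t),\qquad V=(v,w).$$
Then
\begin{equation}\label{pert}
V_t=\cA V-\tfrac12(V^2)_x+R,
\end{equation}
where, with $b=\bar f-\nu$ and $\tilde b=\beta+\bar g-\nu$,
$$\cA V=\cL V+\nu V_x-(\bar UV)_x=\big(Hv-(bv)_x,\,-Hw-(\tilde bw)_x\big)+\cS V.$$
Note that
\begin{equation}\label{b}
b=a\cos x+O(a^{4/3}),\qquad b'=-a\sin x+O(a^2).
\end{equation}

\section{The integral estimates}\label{integral}

For real functions with mean zero, set
$$\|v\|_*^2=\int v\,|D|^{-1}v=4\pi\sum_{n\geq1}\frac{|\hat v_n|^2}n,\qquad\|V\|^2=\|v\|_*^2+\|w\|_2^2.$$
We have $vHv=2\operatorname{Im}\big(\sum_{n\geq1}\hat v_ne^{inx}\big)^2$ and $\sum_{n=1}^{j-1}|\hat v_n\hat v_{j-n}|\leq j\|v\|_*^2$. Hence, for smooth real $\chi$,
\begin{equation}\label{comm}
\Big|\int\chi\,vHv\Big|\leq C\|v\|_*^2\sum_{j\geq2}j|\hat\chi_j|.
\end{equation}

\subsection{An energy for the linearized system}

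The time scale of the problem is $a^{-1}\log(1/a)$, so we need a norm whose growth rate under $\cA$ is a small multiple of $a$. For a quadratic form $q$, we write $q(\cdot,\cdot)$ for its symmetric bilinear form and put $\dot q(V)=2q(V,\cA V)$. Likewise $\dot l(V)=l(\cA V)$ for a linear functional $l$.

\begin{prop}\label{quad}
There exist an integer $n_0\geq1/\varepsilon$, independent of $a$, and a quadratic form
$$q(V)=\|v\|_*^2+\int\tilde b\,w^2+r(V)$$
such that, for all smooth mean zero pairs $V$ and $W$,
\begin{gather}
|r(V,W)|\leq Ca^{-1}\|V\|_{H^{-2}}\|W\|_{H^{-2}},\label{q1}\\
q(V)\geq a\|V\|^2,\qquad q(V)\geq\tfrac{99}{100}\|v^\sharp\|_*^2+\tfrac12\|w^\sharp\|_2^2,\label{q2}\\
|\dot q(V)|\leq\varepsilon a\,q(V).\label{q3}
\end{gather}
Here $V^\sharp=(v^\sharp,w^\sharp)$ is the part of $V$ with frequencies $|n|>n_0$.
\end{prop}

\begin{proof}
Let $\cA_0=\cL+\nu\partial_x$ and $\cB V=-(\Gamma V\cos x)_x$. Then
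\begin{equation}\label{AB}
\|(\cA-\cA_0-a\cB)V\|_{H^{-2}}\leq Ca^2\|V\|,\qquad\widehat{\cB V}_n=-\frac{in}2\Gamma(\hat V_{n-1}+\hat V_{n+1}).
\end{equation}
We denote the Hermitian product of $\mathbb C^2$ by $\langle\cdot,\cdot\rangle$ and use the coordinates
$$\hat V_1=\zeta_0\be_0+\zeta_1\be_1,\qquad\hat V_2=\alpha_0(1,1)+\alpha_1(-1,1).$$

{\it Step 1. The terms of order zero.} For $n\geq1$, $n\neq2$, put
$$G_n=\begin{pmatrix}1/n&\theta_n\\\theta_n&\beta-\nu\end{pmatrix},\qquad\theta_n=\frac{(1/n+\beta-\nu)s_n}{\beta n-2c_n}.$$
The choice of $\theta_n$ makes $G_nM_n$ symmetric. Since $L\geq3$, we have $s_n\leq10^{-n}$ and $|\beta n-2c_n|\geq0.9$, so $|\theta_n|\leq3\cdot10^{-n}$. Thus $G_n$ is comparable to its diagonal part within a factor $2$, and this factor tends to $1$ as $n\to\infty$. The nonnegative form
$$q_0(V)=4\pi\sum_{n\geq1,\ n\neq2}\langle G_n\hat V_n,\hat V_n\rangle$$
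satisfies $q_0(V,\cA_0V)=0$. Define
$$q_1=q_0+\int\bar g\,w^2=q_\infty+r_1,\qquad q_\infty=\|v\|_*^2+\int\tilde b\,w^2.$$
The form $r_1$ is diagonal in frequency, with coefficients $O(10^{-n})$. Using $\partial_x|D|^{-1}=-H$, we find
\begin{equation}\label{q1dot}
\dot q_1(V)=-2\int b\,vHv-2\int\tilde b\,wHw+2q_\infty(V,\cS V)+2r_1(V,\cA V).
\end{equation}
By \eqref{comm} and Lemma \ref{stokes}, the first two terms are $O(a^2)\|V\|^2$. In the last two, the terms not containing $\bar U$ add up to $2q_0(V,\cA_0V)=0$. Hence
$$\dot q_1=a\Sigma+O(a^2)\|V\|^2,$$
where
$$\Sigma(V)=2\cosh L\int w\,(\cS V)_2\cos x+2r_1(V,\cB V)=\re\sum_{n\geq1}\langle K_n\hat V_n,\hat V_{n+1}\rangle.$$
The matrices $K_n$ depend smoothly on $\beta$ and $\nu$, and $|K_n|\leq C_1e^{-n}$. We fix $n_0\geq\max\{3,1/\varepsilon\}$ so large that the terms with $n>n_0$ contribute at most $\frac\varepsilon2q_0$ to $|\Sigma|$, and that $G_n$ is at least $0.999$ times its diagonal part for $n>n_0$.

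{\it Step 2. The terms of order $a$.} We claim that
\begin{equation}\label{K1}
\langle K_1\be_1,(1,1)\rangle=O(\delta).
\end{equation}
Identity \eqref{q1dot} holds for any choice of $\bar U$. Take $\bar U=a\be_0\cos x$ and compare the coefficients of $a$, keeping $\beta$ and $\nu$ fixed. This gives a second formula,
$$\Sigma(V)=2q_0(V,\cB V)+2\cosh L\int w\,(\cA_0V)_2\cos x.$$
Evaluate it at $\beta=\beta_0$, $\nu=0$, on a pair $V$ whose only nonzero coordinates are $\zeta_1$ and $\alpha_0$. Under $\cA_0$ both coordinates rotate with frequency $-\beta_0$. So $\int w^2\cos x=4\pi\re(\zeta_1\overline{\alpha_0})$ is conserved, and the second term vanishes. By \eqref{null}, the first term is a multiple of $\langle G_1\be_0,\be_1\rangle$. This is zero, because $G_1M_1^0$ is symmetric and $\be_0,\be_1$ belong to different eigenvalues. The claim follows.

Next, for any fixed matrix $T_n$, the derivative of $\langle T_n\hat V_n,\hat V_{n+1}\rangle$ along $\cA$ is
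$$\big\langle i\big(T_nM_n^0-(M^0_{n+1})^{\top}T_n\big)\hat V_n,\hat V_{n+1}\big\rangle+O(a)\|V\|^2.$$
For $2\leq n\leq n_0$, Lemma \ref{spec}(iii) allows us to solve the Sylvester equation
$$i\big(T_nM_n^0-(M^0_{n+1})^{\top}T_n\big)=-K_n.$$
For $n=1$ we solve it on $\be_0$ only, by taking $i(M_2^0)^{\top}T_1\be_0=K_1\be_0$ and $T_1\be_1=0$. Set
$$q_2=q_1+a\re\sum_{n=1}^{n_0}\langle T_n\hat V_n,\hat V_{n+1}\rangle.$$
Among the terms of $\Sigma$ with $n\leq n_0$, only $\re\big(\zeta_1\langle K_1\be_1,\hat V_2\rangle\big)$ survives in $\dot q_2$. By \eqref{K1},
\begin{equation}\label{q2dot}
q_2=q_0+O(a)\|V\|^2,\qquad|\dot q_2|\leq\frac\varepsilon2aq_0+Ca\,q_0^{1/2}|\alpha_1|+Ca^2\|V\|^2.
\end{equation}

{\it Step 3. The second mode.} Let $\omega=2\nu-\beta$. By \eqref{AB} and Lemma \ref{spec}(ii),
\begin{align*}
\dot\alpha_0&=i\omega\alpha_0+i(2s_2+\delta)\alpha_1+O(a)q_0^{1/2}+O(a^2)\|V\|,\\
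\dot\alpha_1&=i\omega\alpha_1+i\delta\alpha_0+a\,l(\zeta_0,\hat V_3)+O(a^2)\|V\|,
\end{align*}
where $l$ is complex linear. It does not involve $\zeta_1$, by the second identity in \eqref{null}. By Lemma \ref{spec}, $-\beta_0$ is neither zero nor an eigenvalue of $M_3^0$. So there is a complex linear function $\tilde l(\zeta_0,\hat V_3)$, with bounded coefficients, whose derivative along $\cA$ is $i\omega\tilde l-l+O(a)\|V\|$. Then $\alpha=\alpha_1+a\tilde l$ satisfies
$$\dot\alpha=i\omega\alpha+i\delta\alpha_0+O(a^2)\|V\|,$$
and the equation for $\dot\alpha_0$ remains true with $\alpha$ in place of $\alpha_1$. Let $\mu=\delta^{1/2}=a^{2/3}$ and
$$q_3=\mu|\alpha_0|^2+\mu^{-1}(2s_2+\delta)|\alpha|^2.$$
The leading terms of $\dot q_3$ cancel, and we obtain
\begin{equation}\label{q3dot}
|\dot q_3|\leq C\mu|\alpha_0|\big(aq_0^{1/2}+a^2\|V\|\big)+C\mu^{-1}a^2|\alpha|\,\|V\|.
\end{equation}

We now take $q=q_2+q_3$, which satisfies \eqref{q1}. With $E=q_0+q_3$, we have
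$$|\alpha|^2+|\alpha_1|^2\leq C\mu E,\qquad|\alpha_0|^2+\|V\|^2\leq C\mu^{-1}E.$$
Therefore $q=(1+O(a^{1/3}))E$, and \eqref{q2} follows. Finally, \eqref{q2dot} and \eqref{q3dot} give
$$|\dot q|\leq\Big(\frac\varepsilon2a+Ca\mu^{1/2}+Ca^2\mu^{-1}\Big)E=\Big(\frac\varepsilon2+Ca^{1/3}\Big)aE,$$
which proves \eqref{q3}.
\end{proof}

\subsection{A cubic inequality from convexity}

Write $v_-=\max\{-v,0\}$. The proof of the next lemma compares a function with its averages at all scales, in the spirit of Ledoux \cite{Ld}. For the first inequality it is essential that the constant $3(2-\frac\pi2)$ is less than $\frac32$.

\begin{lem}\label{cubic}
Let $v\in C^\infty(\T)$ have mean zero and satisfy $|D|v\geq-\Lambda$, where $\Lambda>0$. Then, with an absolute constant $C_*$,
$$\int v_-^3\leq3\Big(2-\frac\pi2\Big)\Lambda\|v\|_*^2,\qquad\int|v|^3\leq C_*\Lambda\|v\|_*^2.$$
\end{lem}

\begin{proof}
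For $\rho>0$, the operator
$$(1+\rho^2|D|^2)^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty e^{-s}e^{s\rho^2\partial_x^2}\,\frac{ds}{\sqrt s}$$
is convolution with a probability measure. Hence
$$v_\rho:=v-\rho(1+\rho^2|D|^2)^{-1/2}|D|v\leq v+\Lambda\rho.$$
Integrating over $0<\rho<v_-(x)/\Lambda$ shows that
$$v_-(x)^3\leq3\Lambda\int_0^\infty v_\rho(x)^2\,d\rho.$$
The first inequality now follows from Parseval's identity and
$$\int_0^\infty\Big(1-\frac{\rho|n|}{\sqrt{1+\rho^2n^2}}\Big)^2d\rho=\frac1{|n|}\Big[2s-2\sqrt{1+s^2}-\arctan s\Big]_0^\infty=\frac{2-\pi/2}{|n|}.$$

Next, $\psi=Hv$ satisfies $\psi_x\geq-\Lambda$. Its averages $\psi^\pm_\rho(x)=\rho^{-1}\int_0^\rho\psi(x\pm s)\,ds$ therefore satisfy $\psi^+_\rho\geq\psi-\Lambda\rho$ and $\psi^-_\rho\leq\psi+\Lambda\rho$. As before,
$$|\psi|^3\leq3\Lambda\int_0^\infty\big(|\psi_\rho^+|^2+|\psi_\rho^-|^2\big)\,d\rho.$$
The symbols of these averages have modulus $|\sin(n\rho/2)|/|n\rho/2|$, whose square has integral $\pi/|n|$. Thus $\|\psi\|_3^3\leq6\pi\Lambda\|v\|_*^2$. Since $v=-H\psi$ and $H$ is bounded on $L^3(\T)$, the second inequality follows.
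\end{proof}

In the rest of this section $U$ is an admissible solution, $V$ is the corresponding solution of \eqref{pert}, and $q=q(V(t))$. All statements refer to times at which
\begin{equation}\label{small}
q\leq a^{24}.
\end{equation}

\begin{cor}\label{cubic-cor}
There is an absolute constant $C_0$ such that
$$\|v\|_3^3\leq C_0q,\qquad\frac23\int v_-^3\leq\frac9{10}q,\qquad\|w\|_3^3\leq C_0\varepsilon q.$$
\end{cor}

\begin{proof}
By \eqref{q2} and \eqref{small}, $\|V\|\leq a^{-1/2}q^{1/2}\leq a^3q^{1/3}$. Hence $\|V-V^\sharp\|_3\leq aq^{1/3}$. Also, $\bar U$, $\cS U$ and $V-V^\sharp$ are $O(a)$ in $H^2$. So \eqref{adm} gives
$$|D|v^\sharp\geq-1.01,\qquad|D|(-w^\sharp)\geq-1.01.$$
We apply Lemma \ref{cubic} to $v^\sharp$ and $-w^\sharp$. By \eqref{q2}, $\|v^\sharp\|_*^2\leq\frac{100}{99}q$ and $\|w^\sharp\|_*^2\leq n_0^{-1}\|w^\sharp\|_2^2\leq2\varepsilon q$. Since $(4-\pi)\frac{101}{99}<0.88$, the triangle inequality in $L^3$ finishes the proof.
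\end{proof}

\subsection{The energy estimate}

Define
$$Q=q+\frac13\int v^3+a^N,\qquad\gamma=\frac1{10(1+C_0)}.$$
By Corollary \ref{cubic-cor},
\begin{equation}\label{equiv}
\tfrac12q\leq Q-a^N\leq(1+C_0)q.
\end{equation}
The first component of \eqref{pert} reads
\begin{equation}\label{veq}
v_t+(bv)_x+vv_x=Hv+F,\qquad F=(\cS V+R)_1,
\end{equation}
and \eqref{q2} gives
\begin{equation}\label{F}
\|V\|+\|F\|_{H^2}\leq Ca^{-1/2}Q^{1/2}.
\end{equation}

\begin{theo}\label{energy}
If $\varepsilon$ is small in terms of $L_0$, then
\begin{equation}\label{en1}
\frac{dQ}{dt}\leq(2-\gamma)aQ.
\end{equation}
If in addition $\||D|v\|_\infty\leq a^2$, then
\begin{equation}\label{en2}
\frac{dQ}{dt}\leq C_1\varepsilon aQ.
\end{equation}
\end{theo}

\begin{proof}
By \eqref{pert}, \eqref{veq} and integration by parts,
\begin{align*}
\frac{dq}{dt}&=\dot q(V)-\int v^2Hv+\frac23\int\tilde b'w^3-r\big(V,(V^2)_x\big)+2q(V,R),\\
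\frac d{dt}\,\frac13\int v^3&=\int v^2Hv-\frac23\int b'v^3+\int v^2F.
\end{align*}
The terms $\int v^2Hv$ cancel in the sum. Corollary \ref{cubic-cor} gives $|\int\tilde b'w^3|\leq C_1\varepsilon aq$ and $\|V\|_2^2\leq Cq^{2/3}$. By \eqref{q1}, the embedding $L^1(\T)\subset H^{-1}(\T)$ and \eqref{small},
$$\big|r\big(V,(V^2)_x\big)\big|+\Big|\int v^2(\cS V)_1\Big|\leq Ca^{-1}\|V\|\,\|V\|_2^2\leq Ca^{-3/2}q^{7/6}\leq a^2q.$$
Since $q$ is positive definite and $q(R)\leq Ca^{2N+1}$,
$$|q(V,R)|+\Big|\int v^2R_1\Big|\leq Ca^{N+1/2}q^{1/2}\leq a^2Q.$$
Together with \eqref{q3} and \eqref{b}, these bounds give
\begin{equation}\label{en0}
\frac{dQ}{dt}\leq\frac{2a}3\int v^3\sin x+C_1\varepsilon aQ.
\end{equation}
By Corollary \ref{cubic-cor} and \eqref{equiv},
$$\frac13\int v^3\sin x\leq\frac13\int v^3+\frac23\int v_-^3\leq(Q-a^N)-\frac q{10}\leq(1-\gamma)Q.$$
So \eqref{en1} holds once $C_1\varepsilon\leq\gamma$.

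If $\||D|v\|_\infty\leq a^2$, then Lemma \ref{cubic} and \eqref{q2} give $\|v\|_3^3\leq C_*aq$. In this case \eqref{en0} implies \eqref{en2}.
\end{proof}

\subsection{The weighted estimate at the point of compression}

By \eqref{b}, $b$ has a zero $x_0=\frac\pi2+O(a^{1/3})$, and
\begin{equation}\label{compress}
b'\leq-(1-\varepsilon)a\quad\text{for }|x-x_0|\leq\sqrt\varepsilon.
\end{equation}
Fix an even function $\chi_0\in C_0^\infty(-1,1)$ that is nonincreasing on $[0,1)$, with $\chi_0(0)=1$. Set
$$\ell(t)=\sqrt\varepsilon\,e^{-(1-\varepsilon)at},\qquad\chi(x,t)=\chi_0\Big(\frac{x-x_0}{\ell(t)}\Big),\qquad I(t)=\ell(t)\int\chi v^2.$$

\begin{lem}\label{momentum}
We have
$$\frac{dI}{dt}\geq-Ca^{-1}Q,\qquad\|v\|_3^3\geq\frac{I^{3/2}}{\sqrt2\,\ell^2}.$$
\end{lem}

\begin{proof}
By \eqref{veq},
$$\frac d{dt}\int\chi v^2=\int(\chi_t+b\chi_x-b'\chi)v^2+\frac23\int\chi_xv^3+2\int\chi\,vHv+2\int\chi vF.$$
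By \eqref{compress},
$$\chi_t+b\chi_x=\chi_x\big(b+(1-\varepsilon)a(x-x_0)\big)\geq0,$$
since on the support of $\chi$ both factors are nonpositive for $x\geq x_0$ and nonnegative for $x\leq x_0$. So the first term on the right is at least $(1-\varepsilon)a\int\chi v^2$.

Moreover, $\|\chi_x\|_\infty+\sum_{j\geq1}j|\hat\chi_j|\leq C/\ell$ and $|\int\chi vF|\leq C\|v\|_*\|\chi F\|_{H^1}$. By Corollary \ref{cubic-cor}, \eqref{comm} and \eqref{F}, each of the other three terms is at most $Ca^{-1}Q/\ell$ in absolute value. As $\ell'=-(1-\varepsilon)a\ell$, the first inequality follows. The second is H\"older's inequality $\int\chi v^2\leq(2\ell)^{1/3}\|v\|_3^2$.
\end{proof}

\subsection{The gradient estimate for small slopes}

To start from data that are small in $C^k$, we must use \eqref{en2} for as long as possible. This requires an almost sharp bound on the growth of
$$Z=v_x+iHv_x=v_x+i|D|v.$$
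We use Calder\'on's commutator estimate \cite{Ca} in its periodic form:
\begin{equation}\label{calderon}
\|[H,B]\psi_x\|_s\leq C(s)\|B'\|_\infty\|\psi\|_s,\qquad1<s<\infty.
\end{equation}

\begin{lem}\label{grad}
Let $s=1/\varepsilon$. At times when $\|Z\|_\infty\leq a^2$,
\begin{align*}
\frac d{dt}\|Z\|_s&\leq(2+4\varepsilon)a\|Z\|_s+Ca^{-1/2}Q^{1/2},\\
\frac d{dt}\|v_{xx}\|_2&\leq C_1a\|v_{xx}\|_2+Ca^{-1/2}Q^{1/2}.
\end{align*}
\end{lem}

\begin{proof}
Let $B=b+v$. Differentiating \eqref{veq} and applying $1+iH$, we get
$$Z_t+BZ_x+2b'Z+iZ=Y,$$
where
$$Y=-i[H,B]v_{xx}-2i[H,b']v_x+(1+iH)(F_x-v_x^2-b''v).$$
The commutators $[H,\cos x]$ and $[H,\sin x]$ have finite rank and depend only on the Fourier coefficients with $|n|\leq1$. The function $B-a\cos x$ has Lipschitz constant $O(a^2)$, and $b'+a\sin x=O(a^2)$. By \eqref{calderon}, the boundedness of $H$ on $L^s$, and \eqref{F},
$$\|Y\|_s\leq Ca^2\|v_x\|_s+Ca\|v\|_s+Ca^{-1/2}Q^{1/2}.$$
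Since $W^{1,s}(\T)$ embeds compactly in $L^s(\T)$, the middle term is at most $\varepsilon a\|v_x\|_s+Ca\|v\|_*$. Hence
$$\|Y\|_s\leq2\varepsilon a\|Z\|_s+Ca^{-1/2}Q^{1/2}.$$
Multiplying the equation by $|Z|^{s-2}\overline Z$ and integrating the real part gives
$$\frac d{dt}\|Z\|_s\leq\big(2\|b'\|_\infty+\varepsilon\|B_x\|_\infty\big)\|Z\|_s+\|Y\|_s.$$
The first estimate now follows from \eqref{b}.

For the second, differentiate \eqref{veq} twice and multiply by $v_{xx}$. The term with $H$ drops out, and $\int v_{xx}(vv_x)_{xx}=\frac52\int v_xv_{xx}^2$. By integration by parts and the Poincar\'e inequality, $|\int v_{xx}(bv)_{xxx}|\leq C_1a\|v_{xx}\|_2^2$. We conclude by \eqref{F}.
\end{proof}

\section{Blow-up in finite time}\label{proofs}

\subsection{Nonexistence of global admissible solutions}

\begin{theo}\label{break}
Let $L_0\geq3$ and $k\geq2$. There exist $C,a_0>0$ depending on $L_0$ and $k$ with the following property. Whenever $0<a<a_0$ and \eqref{param} holds, there is a pair $U_0$ of mean zero trigonometric polynomials with
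$$\|\phi[U_0]\|_{C^k(\T\times[0,L])}\leq Ca,$$
such that \eqref{new} has no admissible solution on $[0,Ca^{-1}\log(1/a)]$ with initial value $U_0$.
\end{theo}

\begin{proof}
Let $K=5+12/\gamma$, and fix an integer $N\geq(K+1)(2k+3)$. Set
$$\lambda=\lceil a^{-K}\rceil,\qquad\sigma=\lambda^{-k},\qquad Q_0=\sigma^2\lambda^{-3},$$
so that $a^N\leq Q_0\leq a^{3K}$. Define $0<t_1<t_2$ by
$$\sigma e^{2at_1}=a^3,\qquad e^{\gamma a(t_2-t_1)}=a^{-6}.$$
Then $\lambda e^{at_2}\leq a^{-A}$ for some $A$ depending only on $k$. In particular, $t_2\leq Aa^{-1}\log(1/a)$. The constants $C_1$ do not depend on $\varepsilon$. We may therefore fix $\varepsilon$, depending on $L_0$ and $k$, so that Theorem \ref{energy} applies and
\begin{equation}\label{loss}
(\lambda e^{at_2})^{C_1\varepsilon}\leq a^{-1/4}
\end{equation}
for each of the finitely many constants $C_1\geq2$ used below.

We take $U_0=\bar U+V_0$, where
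$$V_0=(\sigma\lambda^{-1}\cos\lambda x,\,0).$$
The formula for $\phi$ gives $\|\phi[V_0]\|_{C^k}\leq C\lambda^{-2}$, so $\|\phi[U_0]\|_{C^k}\leq Ca$. At $t=0$ we have $\|v\|_*^2=\pi Q_0$ and $\int v^3=0$. Using \eqref{q1}, we obtain
\begin{equation}\label{init}
Q(0)\leq8Q_0,\quad|Z(\cdot,0)|=\sigma,\quad\|v_{xx}(\cdot,0)\|_2\leq C\sigma\lambda,\quad I(0)\geq C^{-1}\lambda Q_0.
\end{equation}
Suppose that an admissible solution exists on $[0,t_2]$.

First we consider $[0,t_1]$. Both \eqref{small} and $\|Z\|_\infty\leq a^2$ hold strictly at $t=0$. As long as they persist, \eqref{en2} and \eqref{loss} give
\begin{equation}\label{stage1}
Q\leq8e^{C_1\varepsilon at}Q_0\leq a^{-1}Q_0.
\end{equation}
The source terms in Lemma \ref{grad} are then at most $Ca^{-1}\sigma\lambda^{-3/2}\leq a\sigma$. Hence
$$\|Z\|_s\leq C\sigma e^{(2+4\varepsilon)at},\qquad\|Z_x\|_2\leq C\sigma\lambda e^{C_1at}.$$
The function $Z$ has mean zero. By the Gagliardo-Nirenberg inequality with $\vartheta=\frac2{s+2}\leq2\varepsilon$, and by \eqref{loss},
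$$\|Z\|_\infty\leq C\|Z\|_s^{1-\vartheta}\|Z_x\|_2^\vartheta\leq C\sigma e^{2at}(\lambda e^{at})^{C_1\varepsilon}\leq Ca^{11/4}.$$
Also $q\leq2Q\leq a^{25}$. Both assumptions are strictly improved, so by continuity \eqref{stage1} holds on all of $[0,t_1]$.

Next we consider $[t_1,t_2]$, where we make no assumption on $Z$. As long as \eqref{small} holds, \eqref{en1} gives
\begin{equation}\label{stage2}
Q(t)\leq a^{-1}Q_0\,e^{(2-\gamma)a(t-t_1)}\leq a^{-1-12/\gamma}Q_0.
\end{equation}
Again $q\leq2Q\leq a^{25}$. So \eqref{small} and \eqref{stage2} hold up to $t_2$. By Corollary \ref{cubic-cor} and the definition of $t_2$,
\begin{equation}\label{upper}
\|v(\cdot,t_2)\|_3^3\leq2C_0\,a^5\,Q_0\,e^{2a(t_2-t_1)}.
\end{equation}

On the other hand, Lemma \ref{momentum}, \eqref{stage1} and \eqref{stage2} give
$$I(0)-I(t_2)\leq Ct_2\,a^{-2-12/\gamma}Q_0\leq a^{-4-12/\gamma}Q_0\leq a\lambda Q_0.$$
By \eqref{init}, $I(t_2)\geq C^{-1}\lambda Q_0=C^{-1}\sigma^2\lambda^{-2}$. Now the second inequality of Lemma \ref{momentum}, the definition of $t_1$ and \eqref{loss} yield
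$$\|v(\cdot,t_2)\|_3^3\geq C^{-1}\sigma Q_0\,e^{2(1-\varepsilon)at_2}\geq a^4\,Q_0\,e^{2a(t_2-t_1)}.$$
For small $a$ this contradicts \eqref{upper}.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{couette}}

\begin{proof}[Proof of Theorem \ref{couette}]
Since $mh\geq4$, the function
$$\Phi(\kappa)=\tanh(m\kappa h)-(1-\kappa^2)m\kappa h$$
satisfies $\Phi(\frac34)<0<\Phi(1)$, and $\Phi'\geq mh(3\kappa^2-1)>1$ on $[\frac34,1]$. So it has exactly one zero $\kappa_m$ there. For small $a$ we can choose $\kappa\in(\kappa_m,1)$ with
$$\Phi(\kappa)=a^{4/3},\qquad\kappa-\kappa_m\leq a^{4/3}.$$
Then $L=m\kappa h$ and $\beta=(1-\kappa^2)L$ satisfy \eqref{param} with $L_0=mh$.

Let $U_0$ be given by Theorem \ref{break}. For small $a$, $\phi[U_0]$ satisfies \eqref{convex}. Hence \eqref{ansatz} defines a real analytic $P_0$ with $\det D^2P_0=\kappa^2$. By \eqref{rel} and the inverse function theorem, $\|p_0-p^\kappa\|_{C^k}\leq Ca$, and therefore $\|p_0-p^{\kappa_m}\|_{C^k}\leq Ca$.

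By Proposition \ref{reduction}, the maximal smooth solution of \eqref{SG} gives an admissible solution of \eqref{new} on $[0,T^*/\kappa)$. Theorem \ref{break} then shows that $T^*\leq Ca^{-1}\log(1/a)$. The remaining assertions are contained in Proposition \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{res}, $0<1-\kappa_m^2\leq\frac4{3mh}$. Choose $m$ so large that $\|p^{\kappa_m}\|_{C^k(\overline\Omega)}<\epsilon_0/2$. Then apply Theorem \ref{couette} with $a$ so small that $Ca<\epsilon_0/2$.
\end{proof}

\end{document}
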